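\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Conj}[Thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rmk}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}

\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\im}{im}
\newcommand{\Fib}{\mathsf F}
\numberwithin{equation}{section}

\begin{document}

\title[Regularity in fixed dimension and codimension]{Castelnuovo--Mumford regularity of varieties of fixed dimension and codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For all $n\geq3$ and $e\geq2$, Choe constructed projective varieties of dimension $n$, codimension $e$ and growing degree $d$ whose regularity is at least of order $d^{\lfloor(n+1)/2\rfloor}$. We raise the exponent to more than $1.52^{n-2}$ in every characteristic, and to the Fibonacci number $\Fib_n$ in positive characteristic. No exponent larger than $\Fib_{n+1}$ can occur, so in positive characteristic the optimal exponent lies between two consecutive Fibonacci numbers. The examples exist in every large degree, and the lower bound already holds for the equations needed to define them as schemes. They are obtained by gluing a hypersurface along a cusp.
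\end{abstract}

\maketitle

\section{Introduction}

The ground field $\Bbbk$ is algebraically closed. Varieties are integral, and an \emph{$n$-fold} is a variety of dimension $n$. A projective variety $X\subseteq\mathbb P^r$ is \emph{nondegenerate} if no hyperplane contains it. Its homogeneous ideal and coordinate ring are denoted by $I(X)$ and $S(X)$.

For a finitely generated graded module $M$ over a standard graded polynomial ring $S$ with irrelevant ideal $\mathfrak m$, the \emph{Castelnuovo--Mumford regularity} is
$$
\reg M=\max\{j-i:\operatorname{Tor}_i^S(M,\Bbbk)_j\neq0\}=\max\{i+j:H^i_{\mathfrak m}(M)_j\neq0\},
$$
and $\reg X$ means $\reg I(X)$. Let $\delta(X)$ be the least integer such that forms of degree at most $\delta(X)$ cut out $X$ as a scheme. Since the regularity bounds the degrees of minimal generators, $\reg X\geq\delta(X)$.

\begin{Conj}[Eisenbud--Goto \cite{EG}]
Every nondegenerate projective variety satisfies $\reg X\leq\deg X-\codim X+1$.
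\end{Conj}

The inequality is a theorem for curves \cite{GLP} and for smooth complex surfaces \cite{Laz}, among other cases. McCullough and Peeva \cite{MP} disproved it, together with every polynomial bound in the degree, and McCullough \cite{McC} later obtained regularity doubly exponential in the degree. The dimension is unbounded in these families. In fixed dimension $n$ a polynomial bound does exist: Hoa's estimate \cite{Hoa} is of order $(\deg X)^{2^n}$. In the other direction, Choe \cite[Theorem 1.2]{Choe} used unprojections to reach the order $(\deg X)^{\lfloor(n+1)/2\rfloor}$ in any fixed dimension $n\geq3$ and codimension $e\geq2$. Han and Kwak \cite{HK} found counterexamples to the conjecture among surfaces.

This paper concerns the best exponent in fixed dimension and codimension. Write $a_d=\Omega(b_d)$, or $b_d=O(a_d)$, if $a_d/b_d$ is bounded below by a positive constant for large $d$. Let $\Fib_1=\Fib_2=1$, $\Fib_3=2,\ldots$ be the Fibonacci numbers, and define
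$$
k_3=2,\quad k_4=3,\quad k_5=4,\quad k_{n+3}=k_{n+1}+2k_n.
$$
By induction $k_n\geq\rho^{n-2}$, where $\rho=1.521\ldots$ is the real root of $x^3=x+2$.

\begin{Thm}\label{main}
Let $n\geq3$ and $e\geq2$ be fixed.
\begin{enumerate}
\item For every sufficiently large $d$ there is a nondegenerate projective $n$-fold $X_d\subset\mathbb P^{n+e}$ of degree $d$ with
$$
\reg X_d\geq\delta(X_d)=\Omega(d^k),\quad\text{where}\quad
k=\begin{cases}
k_n&\text{if }\operatorname{char}\Bbbk=0,\\
\Fib_n&\text{if }\operatorname{char}\Bbbk>0.
\end{cases}
$$
\item Every nondegenerate projective $n$-fold $X\subset\mathbb P^{n+e}$ of degree $d$ satisfies $\reg X=O(d^{\Fib_{n+1}})$, with a constant depending only on $n$ and $e$.
\end{enumerate}
\end{Thm}

Let $\kappa(n,e)$ be the infimum of the numbers $\kappa$ such that $\reg X=O((\deg X)^\kappa)$ for all nondegenerate $n$-folds in $\mathbb P^{n+e}$. The theorem shows that $\kappa(n,e)$ is exponential in $n$ over every $\Bbbk$. In positive characteristic it gives, for every $e\geq 2$,
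$$
\Fib_n\leq\kappa(n,e)\leq\Fib_{n+1},\quad\text{and hence}\quad\lim_{n\to\infty}\kappa(n,e)^{1/n}=\frac{1+\sqrt5}2.
$$
Choe's exponent is improved for all $n\geq4$:
$$
\begin{array}{c|cccccccc}
n&3&4&5&6&7&8&9&10\\ \hline
\lfloor(n+1)/2\rfloor&2&2&3&3&4&4&5&5\\
k_n&2&3&4&7&10&15&24&35\\
\Fib_n&2&3&5&8&13&21&34&55
\end{array}
$$
We do not determine $\kappa(n,e)$ exactly, nor its exponential growth rate in characteristic zero.

Several ingredients have precedents. Storing the generators of an ideal as coefficients of a single polynomial is a device from \cite{CCMPV} and \cite[Section 4]{Choe}. We combine it with a gluing in place of an unprojection, so that an ideal in $n$ affine variables produces an $n$-fold. Raising exponents recursively through a small linear system is the idea of Mayr and Meyer \cite{MM}; in Yap's refinement \cite{Yap} the exponent grows by a factor of about $\sqrt2$ per variable. Our recursions are faster because they keep the nilpotent thickness created in one step and use it in the next.

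Section \ref{secglue} describes the gluing and a language for linear systems of bounded size. Section \ref{secupper} contains the estimate needed for the upper bound. The two recursions are carried out in Section \ref{secfamily}. Section \ref{secproof} deduces the main theorem and ends with an explicit example.

We keep the following notation.
\begin{itemize}
\item $A=\Bbbk[x_1,\ldots,x_n]$, and $P$ is its localization at the origin.
\item $P_c\subseteq P$ is the localization of $\Bbbk[x_c,\ldots,x_n]$ at the origin. This subring maps isomorphically onto $P/(x_1,\ldots,x_{c-1})$.
\item Regular sequences in a local ring lie in the maximal ideal. Recall that a Noetherian local $\Bbbk$-algebra is flat over the polynomial subring generated by a regular sequence.
\end{itemize}

\section{Gluing and definability}\label{secglue}

\subsection{Gluing along a cusp}

The next theorem transfers the generating degree of an arbitrary colon ideal to a variety. For fixed $m$ and $e$, the degree of the variety can be taken linear in $D$.

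\begin{Thm}[Gluing]\label{glue}
Let $f\neq0$ and $b_0,\ldots,b_m$ be elements of $A$ of degree at most $D$. Suppose that the ideal
$$
J=(f,b_1,\ldots,b_m):b_0
$$
is not generated by polynomials of degree less than $N$. Let $e\geq2$ and put $h=\max\{m+3,(e-1)(m+2)\}$. Then for every $d\geq h(D+m+2)$ there is a nondegenerate projective $n$-fold $X\subset\mathbb P^{n+e}$ with $\deg X=d$ and $\delta(X)\geq N$.
\end{Thm}

\begin{proof}
Put $a=m+2$, and let $H$ be the numerical semigroup generated by $a$ and $a+1$. Its largest gap is $\gamma=a^2-a-1<d$, and it is symmetric: an integer $s$ belongs to $H$ exactly when $\gamma-s$ does not. Choose $\ell\in A$ of degree one not dividing $f$, and set
$$
G=t^d+\ell\Big(f-\sum_{j=0}^mb_jt^{m+1-j}\Big)\in A[t].
$$
It is irreducible by Eisenstein's criterion at $\ell$. Let $X$ be the projective closure of the image of $V(G)\subset\mathbb A^{n+1}$ under
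$$
(x,t)\longmapsto(x,t^{a+1},t^a,t^{2a},\ldots,t^{(e-1)a})\in\mathbb A^{n+e}.
$$
A nonzero polynomial of degree at most one pulls back to a nonzero polynomial of $t$-degree at most $h<d$. Hence $X$ is nondegenerate.

Dehomogenization identifies $S(X)_j$ with a subspace of the domain $A[t]/(G)$, which has the basis $x^\mu t^i$, $0\leq i<d$. Give each $x_i$ weight $h$ and give $t$ weight $1$. Reduction modulo $G$ does not increase weights, so $S(X)_j$ lies in the span of the basis elements with $|\mu|\leq j$. On the other hand, each $t^{\gamma+1+i}$ is a monomial in $t^a$ and $t^{a+1}$. So for some $j_0$ independent of $j$, the space $S(X)_j$ contains $t^{\gamma+1}$ times every basis element with $|\mu|\leq j-j_0$. Therefore $\dim S(X)_j=dj^n/n!+O(j^{n-1})$, and $X$ has dimension $n$ and degree $d$.

Pullback maps the coordinate ring of $\mathbb A^{n+e}$ onto $C=\bigoplus_{s\in H}At^s$, and it maps the ideal of $X\cap\mathbb A^{n+e}$ onto $GQ$, where
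$$
Q=\{g\in A[t]:Gg\in C\}.
$$
For $0\leq j\leq m$ put $s_j=ma+j\in H$, and note that $s_j=\gamma-(m+1-j)$. Write $g=\sum g_it^i$, with $g_i=0$ for $i<0$. By the symmetry of $H$, we have $g\in Q$ if and only if
\begin{equation}\label{gaps}
fg_{\gamma-s}=\sum_{j=0}^mb_jg_{s_j-s}\quad\text{for all }s\in H.
\end{equation}
The case $s=0$ shows that $g_{s_0}\in J$. Conversely, if $\sum b_jv_j=fv$ in $A$, then $g=\sum v_jt^{s_j}+vt^\gamma$ satisfies \eqref{gaps}. This is clear for $s=0$. For $0\neq s\in H$ both sides vanish, because $\gamma-s\notin H\cup\{\gamma\}$ and $s_j-s<s_0$. Thus the $A$-linear map $g\mapsto g_{s_0}$ sends $Q$ onto $J$.

Suppose that $\delta(X)<N$. Then $GQ$, and hence $Q$, is generated over $C$ by elements of degree less than $N$ in $x_1,\ldots,x_n$. Multiplying these by the $t^s$ with $s\in H$ gives generators over $A$ with the same property. Their images generate $J$, contrary to the hypothesis.
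\end{proof}

\subsection{Definable modules}

Let $p$ be the characteristic of $\Bbbk$ if it is positive, and let $p=2$ otherwise. In this subsection and in Section \ref{secfamily}, all objects depend on a parameter $E$ that runs over the sufficiently large powers of $p$. A \emph{constant} is independent of $E$. The following is a version, with bounds, of positive primitive definability in the model theory of modules \cite{Prest}.

\begin{Def}
Let $r$ be a constant. A submodule $L\subseteq P^r$ is \emph{definable} if
$$
L=\{u\in P^r:\Phi\cdot(u,v)^{\mathrm T}\equiv0\bmod(x_1^{cE},x_2^{cE})\text{ for some vector $v$ over }P\},
$$
where $c\geq1$ is a constant integer and $\Phi$ is a matrix over $A$ of constant size whose entries have degree $O(E)$.

A \emph{definable module} is a quotient $L/L'$ of two definable submodules $L'\subseteq L\subseteq P^r$. A submodule of it is definable if its preimage in $L$ is. A $P$-linear map of definable modules is definable if its graph is. An element of $P$ is an \emph{operator} on a definable module if multiplication by it is a definable map.
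\end{Def}

One can replace $c$ by any larger constant $c'$, by multiplying $\Phi$ by $(x_1x_2)^{(c'-c)E}$. Hence definable conditions are closed under conjunction, under existential quantification, and under linear substitutions with coefficients of degree $O(E)$. This gives the following rules, which we apply a constant number of times.
\begin{enumerate}
\item Sums and intersections of definable submodules are definable, and so are their images and preimages under definable maps.
\item Sums and composites of definable maps are definable. So are the maps they induce on definable subquotients, and the inverses of definable isomorphisms.
\item Polynomials of degree $O(E)$ are operators. Operators on $M$ are closed under sums, products and inversion of units of $P$. They remain operators on any module definably isomorphic to a definable subquotient of $M^r$.
\item Let $g(t)$ be monic of constant degree $\nu$, with coefficients that are operators on $M$. Then $M[t]/gM[t]=M^\nu$ is definable, and $t$ acts definably on it, by the companion matrix.
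\end{enumerate}

\begin{Lem}\label{colon}
Every definable ideal of $P$ is the extension of an ideal $(f,b_1,\ldots,b_m):b_0$ of $A$, where $m$ is constant, $f\neq0$, and $f,b_0,\ldots,b_m$ have degree $O(E)$.
\end{Lem}

\begin{proof}
Let $\Phi_i$ be the rows of $\Phi$. Put $f_i=x_2^{cE}+\lambda_ix_1^{cE}$ with distinct $\lambda_i\in\Bbbk$, and let $f=\prod f_i$. The $i$-th congruence holds if and only if $f_i$ divides $\Phi_i\cdot(u,v)^{\mathrm T}+x_1^{cE}v_i'$ for some $v_i'\in P$. The $f_i$ are pairwise coprime, so these divisibilities together are equivalent to
$$
\sum_i\frac f{f_i}\big(\Phi_i\cdot(u,v)^{\mathrm T}+x_1^{cE}v_i'\big)\equiv0\bmod f.
$$
Let $b_0$ be the coefficient of $u$, and let $b_1,\ldots,b_m$ be the coefficients of the other unknowns. The lemma follows because colon ideals commute with localization.
\end{proof}

The simplest way to produce a new operator is the substitution behind the examples of Mayr--Meyer \cite{MM} and Caviglia \cite{Cav}.

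\begin{Lem}\label{power}
Let $R=P_c$, let $w,y$ be a regular sequence in $R$, and let $u\in R$, $\eta,\eta'\in R^\times$ and $q\geq1$. Let $M$ be a definable module which, as an $R$-module, is free over $R/\mathfrak q$ for an ideal $\mathfrak q\subseteq(w,y)^{q+1}$. If $w,y,u,\eta w^q,\eta'y^q$ are operators on $M$, then $\eta u^q/\eta'$ is an operator on $M/(w,y)M$.
\end{Lem}

\begin{proof}
The sequence $w-uy,y$ is regular, and $\mathfrak q\subseteq(w-uy,y^{q+1})$. So $\eta'y^q$ induces a definable injection
$$
\iota:M/(w,y)M\longrightarrow M/(w-uy,y^{q+1})M.
$$
The definable map induced by $\eta w^q$ equals $(\eta u^q/\eta')\iota$. Compose it with the inverse of $\iota$ on $\im\iota$.
\end{proof}

\section{Regularity and degrees of generators}\label{secupper}

Here we prove the estimate behind Theorem \ref{main}(2). As in \cite{CS,Hoa}, the problem is to bound the zeroth local cohomology. We do so by constructing annihilators from minors, using the first case of the Buchsbaum--Eisenbud factorization \cite{BE}.

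\begin{Lem}\label{minors}
Let $R$ be a polynomial ring over $\Bbbk$, and let $\varphi:L\to L'$ be a map of finite free $R$-modules, of rank $r$ and with cokernel $M$. Let $\mathfrak b$ be the ideal generated by the $r\times r$ minors of $\varphi$ divided by their greatest common divisor. Let $f$ be an endomorphism of $M$ whose kernel is the torsion submodule $T$. Then $\mathfrak b$ kills every element of $M/fM$ that is killed by two coprime nonzero elements $g,h\in R$.
\end{Lem}

\begin{proof}
Let $K$ be a submodule of a finite free module $L_0$ with $L_0/K$ torsion-free. Scale the Pl\"ucker vector of $K$ so that its entries lie in $R$ and have no common factor, and let $\pi$ be a nonzero entry. Over the fraction field, project $L_0$ along $K$ onto the complementary coordinate subspace determined by $\pi$. By Cramer's rule, $\pi$ times this projection is defined over $R$. Hence multiplication by $\pi$ on $L_0/K$ factors through a free module. It follows that
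\begin{equation}\label{divide}
hu=gv\text{ in }L_0/K\quad\Longrightarrow\quad(\pi u,\pi v)=(gz,hz)\text{ for some }z\in L_0/K.
\end{equation}

The matrix $\bigwedge^r\varphi$ has rank one. So each nonzero generator of $\mathfrak b$ is, up to a scalar, a product $\pi\pi'$ of such Pl\"ucker coordinates of $\ker\varphi$ and of $\ker(L'\to M/T)$. Suppose that $gm=fm_1$ and $hm=fm_2$ in $M$. Then $hm_1=gm_2$ in $M/T$. By \eqref{divide} there is $m_0\in M$ with $\pi'm_1\equiv gm_0$ and $\pi'm_2\equiv hm_0$ modulo $T$. Thus $m'=\pi'm-fm_0$ is killed by $g$ and $h$. Lift it to $\widetilde m\in L'$, and apply \eqref{divide} to $g\widetilde m$ and $h\widetilde m$ in $\im\varphi\cong L/\ker\varphi$. This gives $\pi\widetilde m\in\im\varphi$, so $\pi m'=0$ and $\pi\pi'm\in fM$.
\end{proof}

\begin{Prop}\label{upper}
Let $S$ be a standard graded polynomial ring in $N\geq2$ variables, and let $0\neq I\subsetneq S$ be a homogeneous ideal generated in degrees at most $D$. Then $\reg I=O(D^{\Fib_{N-1}})$, with a constant depending only on $N$.
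\end{Prop}

\begin{proof}
Define
$$
a_1=a_2=D,\qquad D_c=D+a_1+\cdots+a_c\ \ (c\geq0),\qquad a_{c+2}=a_{c+1}D_c\ \ (c\geq1).
$$
For $c\geq1$, both $a_c$ and $D_c$ are $O(D^{\Fib_c})$. We construct a regular sequence of forms $f_1,\ldots,f_N$ with $\deg f_c=a_c$, and subrings $S=R_0\supset\cdots\supset R_{N-1}$, where $R_c$ is generated by $N-c$ linear forms and $S_c=S/(f_1,\ldots,f_c)$ is finite over $R_c$. Put $M_c=S_c/IS_c$, let $T_c$ be its $R_c$-torsion submodule, and let $r_c$ be its minimal number of generators over $R_c$ minus its rank. We require
\begin{equation}\label{invariant}
f_{c+1}T_c=0\quad\text{and}\quad r_cD_c\leq a_{c+2}.
\end{equation}
For $c=0$ take any nonzero $f_1\in I_D$, and note that $r_0=1$.

Assume that $R_c$ and $f_1,\ldots,f_{c+1}$ have been chosen. The $R_c$-module $S_c$ is free with generators in degrees at most $a_1+\cdots+a_c$. So the relations of $M_c$ over $R_c$ are generated in degrees at most $D_c$. Its minimal presentation matrix has rank $r_c$, and its $r_c\times r_c$ minors have degree at most $r_cD_c\leq a_{c+2}$. An element of $M_c$ killed by a power of $f_{c+1}$ has support of dimension less than $N-c$, so it belongs to $T_c$. Therefore
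\begin{equation}\label{torsion}
(0:_{M_c}f_{c+1})=T_c\quad\text{and}\quad T_c\cap f_{c+1}M_c=0.
\end{equation}

Suppose that $s=N-c\geq2$. Choose a general basis $\ell_1,\ldots,\ell_s$ of the linear forms of $R_c$, and set $R_{c+1}=\Bbbk[\ell_1,\ldots,\ell_{s-1}]$. Then $S_{c+1}$ is finite over $R_{c+1}$, and one of the minors above is nonzero modulo $\ell_1,\ldots,\ell_{s-1}$. So the $\Bbbk[\ell_s]$-module $Q=M_c/(\ell_1,\ldots,\ell_{s-1})M_c$ has the same rank as $M_c$, and its torsion has length at most $a_{c+2}$. The minimal number of generators of $M_{c+1}$ over $R_{c+1}$ is therefore
$$
\dim_\Bbbk Q/f_{c+1}Q\leq a_{c+2}+a_{c+1}\rank_{R_c}M_c.
$$
The quotient $(M_c/T_c)/f_{c+1}(M_c/T_c)$ of $M_{c+1}$ has rank $a_{c+1}\rank_{R_c}M_c$ over $R_{c+1}$, as $f_{c+1}$ is injective on $M_c/T_c$. Hence $r_{c+1}\leq a_{c+2}$, and $r_{c+1}D_{c+1}\leq a_{c+3}$.

The module $T_{c+1}$ has dimension at most $s-2$. So it is killed by the ideal $\mathfrak b\subseteq R_c$ that Lemma \ref{minors} attaches to the minimal presentation of $M_c$. This ideal is generated in degrees at most $a_{c+2}$ and lies in no prime of height one. The associated primes of $S_{c+1}$ contract to primes of height one in $R_c$. Thus a general form $f_{c+2}\in\mathfrak b$ of degree $a_{c+2}$ is a nonzerodivisor on $S_{c+1}$. This proves \eqref{invariant} for $c+1$ and completes the construction.

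By \eqref{torsion}, $H^0_{\mathfrak m}(S/I)$ embeds in $H^0_{\mathfrak m}(M_{N-1})$. The module $M_{N-1}$ has relations of degree at most $D_{N-1}$ over a polynomial ring in one variable, so its torsion vanishes in degrees at least $D_{N-1}$. For a general linear form $\ell$ one has
$$
\reg S/I=\max\{\reg H^0_{\mathfrak m}(S/I),\ \reg S/(I,\ell)\}
$$
by \cite[Proposition 20.20]{Eis}. Induction on $N$, starting from the trivial case $N=1$, gives $\reg I\leq D_{N-1}$.
\end{proof}

\section{Families of definable ideals with generators of high degree}\label{secfamily}

This section supplies the input for the gluing theorem.

\begin{Thm}\label{family}
Let $n\geq3$. The ideal $(x_1,\ldots,x_{n-1},x_n^{E^k})\subset P$ is definable for $k=k_n$ in every characteristic, and for $k=\Fib_n$ in positive characteristic.
\end{Thm}

Both proofs pass to a hypersurface on which the elements $w,y$ of Lemma \ref{power} split into factors. Ideals generated by high powers of these factors can then be recovered from $w^q$ and $y^q$.

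\subsection{Arbitrary characteristic}

Modulo one more element $z$, the exponent $q$ in Lemma \ref{power} can be replaced by $q^2$. It is essential that $z^q$ is not assumed to be an operator.

\begin{Prop}\label{square}
Let $w,y,z,u$ be a regular sequence in $R=P_c\cong P/(x_1,\ldots,x_{c-1})$, let $q\geq1$, and let $\mathfrak q\subseteq(w,y)^{10q}$ be an ideal with definable preimage in $P$. Suppose that $w,y,z,u$ and unit multiples $W=\eta w^q$, $Y=\eta'y^q$ are operators on $R/\mathfrak q$. Then a unit multiple of $u^{q^2}$ is an operator on $R/(w,y,z)$.
\end{Prop}

\begin{proof}
\emph{Step 1: a polynomial identity.} In the polynomial ring $\Bbbk[v][s,t]$, graded by the degree in $s,t$, put
$$
\mathfrak c=(st^{q-1}-v(t-s)^q,\ s^{q+1}).
$$
We claim that for some $\varepsilon\in1+v\Bbbk[v]$,
\begin{equation}\label{identity}
v^qt^{2q-1}-\varepsilon s^qt^{q-1}\in\mathfrak c,\quad\text{and that}\quad(\mathfrak c:t^{2q-1})\cap\Bbbk[v]=0.
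\end{equation}
Set $t=1$ and compute modulo $s^{q+1}$, where $\sigma=(1-s)^q$ is a unit. The element $\Sigma=\sum_{j=0}^qv^{q-j}s^j\sigma^{-j-1}$ satisfies $(v\sigma-s)\Sigma=v^{q+1}$ and $\Sigma\equiv s^q\bmod v$. Write $\Sigma=v\Sigma_1+\varepsilon s^q$ with $\deg_s\Sigma_1<q$ and $\varepsilon\in1+v\Bbbk[v]$. Then $v^q=(v\sigma-s)\Sigma_1+\varepsilon s^q$, and homogenizing in degree $2q-1$ gives the first assertion. If $\alpha\in\Bbbk[v]$ and $\alpha t^{2q-1}\in\mathfrak c$, then $\alpha=(v\sigma-s)g$ with $\deg_sg<q$. Hence $\alpha\Sigma=v^{q+1}g$, and the coefficient of $s^q$ gives $\alpha\varepsilon=0$. This proves the second assertion.

\emph{Step 2: powers of a factor.} Let
$$
B=R[s]/(s(s+z)-w,\ suz-y),\qquad t=s+z,\qquad\mathfrak n=(s,t)B.
$$
This is a local ring with $B/sB=R/(w,y)$ and $B/\mathfrak n=R/(w,y,z)$. It equals $R\otimes_{\Bbbk[w,y,z,u]}\Bbbk[s,t,u]$, so it is flat over $\Bbbk[s,t,u]$. Put $v=\eta'u^q/\eta$. Then $s,t,v$ is a regular sequence in $B$, so $B$ is also flat over $\Bbbk[s,t,v]$. The module $B/\mathfrak qB$ is definable, and $s$ acts definably on it. Definability below is understood modulo $\mathfrak q$. Note that $\mathfrak qB\subseteq\mathfrak n^{20q}$, since $w,y\in\mathfrak n^2$.

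For $j=1,2,3$ the ideal $\mathfrak a_j=(W^jB+\mathfrak qB):Y^j$ is definable, and
\begin{equation}\label{sandwich}
t^{jq}B\subseteq\mathfrak a_j\subseteq t^{jq}B+\mathfrak n^{14q}.
\end{equation}
Indeed, in $\Bbbk[u][s,t]$ the elements $w=st$ and $y=su(t-s)$ are quadratic forms, and $(w^{jq}):y^{jq}=(t^{jq})$. Hence $((w^{jq})+(s,t)^{20q}):y^{jq}=(t^{jq})+(s,t)^{20q-2jq}$, and this equality extends to $B$ by flatness.

By Lemma \ref{power}, $\xi z^q$ is an operator on $B/sB$, where $\xi=\eta/\eta'$. So
$$
\Gamma_j=\{(r,g)\in R\oplus\mathfrak a_j:g\equiv\xi^jz^{jq}r\bmod sB\}
$$
is definable. It contains $(r,\xi^jt^{jq}r)$ for every $r\in R$. Conversely,
\begin{equation}\label{leading}
(r,g)\in\Gamma_j\quad\Longrightarrow\quad g\equiv\xi^jt^{jq}r\bmod\mathfrak n^{jq+1}.
\end{equation}
To see this, write $g\equiv t^{jq}g_0\bmod\mathfrak n^{14q}$ using \eqref{sandwich}, reduce modulo $s$, and cancel the nonzerodivisor $z^{jq}$ of $B/sB$. The result is $g_0\equiv\xi^jr\bmod\mathfrak n$.

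\emph{Step 3: the operator.} Put $h=s^qt^{2q+1}$. Since $sW-tY=\eta s^qt(st^{q-1}-vz^q)$ and $wW^2=\eta^2hs^{q+1}$, the definable ideal $\mathfrak b=(sW-tY)\mathfrak a_2+wW^2B+\mathfrak qB$ satisfies
$$
h\mathfrak cB\subseteq\mathfrak b\subseteq h\mathfrak cB+\mathfrak n^{14q}.
$$
Consider the definable submodule
$$
\Gamma=\{(r,r')\in R^2:W^2g-Wg'\in\mathfrak b\text{ for some }g,g'\text{ with }(r,g)\in\Gamma_1,\ (r',g')\in\Gamma_3\}.
$$
We have $W^2t^q=\eta^2hs^qt^{q-1}$ and $Wt^{3q}=\eta ht^{2q-1}$. By the first part of \eqref{identity}, $\Gamma$ contains $(r,\theta r)$ for all $r\in R$, where
$$
\theta=\eta v^q/(\xi^2\varepsilon)
$$
is a unit multiple of $u^{q^2}$. If $(0,r')\in\Gamma$, then \eqref{leading} gives
$$
r'ht^{2q-1}\in h\mathfrak cB+\mathfrak n^{5q+1}.
$$
In $\Bbbk[v][s,t]$ the ideal $(h\mathfrak c+(s,t)^{5q+1}):ht^{2q-1}$ is homogeneous and contains $(s,t)$. It equals $(s,t)$ by the second part of \eqref{identity}. Flatness now gives $r'\in\mathfrak n$, that is, $r'\in(w,y,z)R$. So the image of $\Gamma$ in $(R/(w,y,z))^2$ is the graph of $\theta$.
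\end{proof}

\begin{proof}[Proof of Theorem \ref{family} for $k=k_n$]
Define
$$
(\alpha_1,\beta_1,\gamma_1)=(1,1,1),\qquad(\alpha_{c+1},\beta_{c+1},\gamma_{c+1})=(\beta_c-\alpha_c,\ \gamma_c,\ \gamma_c+2\alpha_c).
$$
Then $0\leq\alpha_c\leq\beta_c\leq\gamma_c$ for all $c$. The recursion has characteristic polynomial $x^3-x-2$, and $\alpha_c+\gamma_c=2,3,4$ for $c=1,2,3$. Thus $\alpha_c+\gamma_c=k_{c+2}$. For $1\leq c\leq n-2$ and a constant integer $C\geq1$ put
$$
I_c(C)=(x_1,\ldots,x_{c-1},\ x_c^{CE^{\alpha_c}},\ x_{c+1}^{CE^{\beta_c}})\subset P.
$$
We claim that $I_c(C)$ is definable, and that for all $j\geq c$ and $0\leq i\leq\gamma_c$ some unit multiple of $x_j^{E^i}$ is an operator on $P/I_c(C)$. The units can always be taken in $P_c$.

The claim is clear for $c=1$. Assume it for some $c<n-2$ and all $C$. On $P/I_c(10C)$ take $q=E^{\alpha_c}$ and $w=x_c$, and let $y,z$ be operators that are unit multiples of
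$$
x_{c+1}^{CE^{\beta_c-\alpha_c}}\quad\text{and}\quad x_{c+2}^{CE^{\gamma_c}}.
$$
Unit multiples of $w^q$ and $y^q$ are operators, and the image of $I_c(10C)$ in $P_c$ lies in $(w,y)^{10q}$. The ideal $I_{c+1}(C)=I_c(10C)+(w,y,z)$ is definable. Let $j\geq c+3$ and $i\leq\gamma_c$, and apply Lemma \ref{power} and Proposition \ref{square} to an operator $u$ that is a unit multiple of $x_j^{E^i}$. Together with $u$ itself, we obtain operators on $P/I_{c+1}(C)$ with exponents $E^i$, $E^{i+\alpha_c}$ and $E^{i+2\alpha_c}$. As $\alpha_c\leq\gamma_c$, these cover all powers of $E$ up to $E^{\gamma_{c+1}}$. For $j=c+1,c+2$, the operators with $i\leq\gamma_c$ are inherited, and $x_j^{E^i}$ acts as zero if $i>\gamma_c$. The claim follows.

Finally let $c=n-2$. Apply Lemma \ref{power} to $P/I_c(2)$ with $w=x_{n-2}$, $y=x_{n-1}$, $q=E^{\alpha_c}$ and $u$ a unit multiple of $x_n^{E^{\gamma_c}}$. A unit multiple of $x_n^{E^{k_n}}$ is then an operator on $P/(x_1,\ldots,x_{n-1})$, and its image gives the required ideal.
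\end{proof}

\subsection{Positive characteristic}

Now let $\operatorname{char}\Bbbk=p>0$. The additivity of the Frobenius map gives a step in which the new nilpotent variable also has its exponent raised. Say that a positive integer has \emph{order $i$} if it equals $p^jE^i$ for a constant $j\in\mathbb Z$. The order of a power of a variable is the order of its exponent.

\begin{Prop}\label{frobenius}
Let $1\leq c\leq n-2$, and let $a$ and $b$ have orders $\Fib_c$ and $\Fib_{c+1}$. Let $\Theta$ be a finite set of powers of $x_c,\ldots,x_n$ of orders at most $\Fib_{c+1}$. Then there is a definable module $M$ such that
\begin{enumerate}
\item as a module over the subring $P_c$, it is free over $P_c/(x_c^a,x_{c+1}^b)$,
\item the elements of $\Theta$ are operators on $M$, and
\item there is a definable surjection $M\to P/(x_1,\ldots,x_{c+1})$.
\end{enumerate}
\end{Prop}

The variables $x_1,\ldots,x_{c-1}$ need not act as zero on $M$.

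\begin{proof}
For $c=1$ take $M=P/(x_1^a,x_2^b)$. Assume the proposition for some $c<n-2$, and let $a',b',\Theta'$ be data for $c+1$. We may assume that $\Theta'$ contains $x_{c+1}^{a'}$ and $x_{c+2}^{b'}$.

\emph{Step 1: a hypersurface on which $w$ and $y$ split.} List the elements of $\Theta'$ that are powers of $x_{c+2},\ldots,x_n$ of order greater than $\Fib_{c+1}$ as $\theta_3,\ldots,\theta_{\nu-1}$. One of them is $x_{c+2}^{b'}$. Fix a constant power $m\geq\nu$ of $p$, and put
$$
q=a'/E^{\Fib_{c+1}-\Fib_c},\quad w=x_c,\quad y=x_{c+1}^{ma'/q},\quad z=x_{c+2}^{mb'/q},\quad u_i=\theta_i^{1/q}.
$$
Here $q$ is a power of $p$ of order $\Fib_c$. Since $\Fib_{c+2}-\Fib_c=\Fib_{c+1}$, all of $w,y,w^q,y^q,z,u_i$ are powers of variables of order at most $\Fib_{c+1}$. Let $C$ be a constant power of $p$ that is large in terms of $\nu$. The induction hypothesis gives a module $M$, free over $P_c/(w^{Cq},y^{Cq})$, on which these powers are operators, as are all elements of $\Theta'$ of order at most $\Fib_{c+1}$.

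Write $\Lambda=P_{c+2}$. Choose distinct $\zeta_1,\ldots,\zeta_{\nu-1}\in\Bbbk^\times$, and set
$$
\lambda_0=0,\quad\lambda_1=\zeta_1,\quad\lambda_2=\zeta_2,\quad\lambda_i=\zeta_i+u_i\ \ (3\leq i<\nu).
$$
Their pairwise differences are units of $\Lambda$. The elements $f_i=t+\lambda_iz$ are pairwise nonassociate primes of the factorial ring $B=\Lambda[t]$. Make $B$ an algebra over $\Lambda[w,y]$ by
$$
y\longmapsto\prod_{i=0}^{\nu-1}f_i,\qquad w\longmapsto\prod_{i=0}^{\nu-1}f_i^{\,i+1}.
$$
The module
$$
\widetilde M=M\otimes_{\Lambda[w,y]}B=M[t]\Big/\Big(\prod f_i-y,\ \prod f_i^{\,i+1}-w\Big)M[t]
$$
is definable, since the first relation is monic in $t$. It is free over $B/y^{Cq}B$, because $M$ is free over $\Lambda[w,y]/(w^{Cq},y^{Cq})$ and $y$ divides $w$ in $B$.

\emph{Step 2: definable products of the factors.} For $h:\{0,\ldots,\nu-1\}\to\mathbb Z_{\geq0}$ write $f^h=\prod f_i^{h(i)}$. A convex $h$ is the maximum of the affine functions that agree with it at two consecutive integers. These have the form $i\mapsto\alpha+\beta(i+1)$ with $\alpha,\beta\in\mathbb Z$. Comparing orders of vanishing along the $f_i$ gives
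$$
f^{qh}B=\bigcap_{(\alpha,\beta)}\big(y^{q\alpha^+}w^{q\beta^+}B:y^{q\alpha^-}w^{q\beta^-}\big),
$$
where $\alpha^\pm=\max\{\pm\alpha,0\}$, and likewise for $\beta$. If $C$ is so large that each $y^{\alpha^+}w^{\beta^+}$ divides $y^C$ in $B$, the same formula holds in the free $B/y^{Cq}B$-module $\widetilde M$. As $w^q$ and $y^q$ are operators, $f^{qh}\widetilde M$ is then definable.

We apply this to $h_0(i)=2i^2$ and to the functions obtained from it by adding one or two unit vectors. All of them are convex, and they depend only on $\nu$. Put
$$
g=f^{qh_0},\qquad\mathfrak n=(f_0^q,f_1^q)B=(t^q,z^q)B.
$$
Then $\mathfrak ng\widetilde M$, $\mathfrak n^2g\widetilde M$ and all $f_i^qg\widetilde M$ are definable. Moreover $y^{Cq}\in\mathfrak n^2g$, as $C$ is large.

\emph{Step 3: operators as cross-ratios.} Let $V=\mathfrak ng\widetilde M/\mathfrak n^2g\widetilde M$ and $Q=\widetilde M/\mathfrak n\widetilde M$. Since $t^q,z^q$ is a regular sequence in $B$, the elements $t^qg$ and $z^qg$ give an isomorphism $Q\oplus Q\cong V$ of abstract modules. Put $\mu_i=\lambda_i^q$. Then $f_i^q=t^q+\mu_iz^q$, so the image of $f_i^qg\widetilde M$ in $V$ is
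$$
V_i=\{(r,\mu_ir):r\in Q\}.
$$
These are definable submodules, and any two of them are complementary. For $i\geq2$, projection along $V_i$ is a definable isomorphism
$$
\pi_i:V_1\longrightarrow V_0,\qquad(r,\mu_1r)\longmapsto((1-\mu_1/\mu_i)r,0).
$$
The map $\pi_2^{-1}\pi_i$ shows that $(1-\mu_1/\mu_i)/(1-\mu_1/\mu_2)$ is an operator on $V_1$. Since $\mu_1,\mu_2\in\Bbbk^\times$, so are $\mu_i$ and, for $i\geq3$, $\theta_i=\mu_i-\zeta_i^q$. Hence
$$
M'=V_1/(x_{c+1}^{a'},x_{c+2}^{b'})V_1
$$
is definable. It satisfies (2): the $\theta_i$ are operators, the operators of order at most $\Fib_{c+1}$ are inherited from $M$, and powers of $x_{c+1}$ of larger order act as zero.

\emph{Step 4: freeness.} We have $x_{c+1}^{a'}=y^{q/m}$ and $x_{c+2}^{b'}=z^{q/m}$. In $B$, the congruence $y\equiv t^\nu\bmod z$ gives $y^{q/m}\equiv t^{\nu q/m}\bmod z^{q/m}$. So $\mathfrak n\subseteq(y^{q/m},z^{q/m})B$, and multiplication by $g_1=f_1^qg$ induces an isomorphism
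\begin{equation}\label{iso}
\widetilde M/(x_{c+1}^{a'},x_{c+2}^{b'})\widetilde M\cong M'.
\end{equation}
Eliminating $w$, we see that as a $P_{c+1}$-module the left side is a direct sum of copies of
$$
\big(P_{c+1}/(x_{c+1}^{a'},x_{c+2}^{b'})\big)[t]\Big/\Big(\prod f_i-y\Big).
$$
The relation is monic in $t$, so (1) holds.

\emph{Step 5: the surjection.} Identify $\Lambda$ with $P/(x_1,\ldots,x_{c+1})$. The surjection from $M$ gives a definable surjection
$$
\psi:\widetilde M\longrightarrow\widetilde M/t\widetilde M=M/(w,y)M\longrightarrow\Lambda.
$$
Since $h_0(0)=0$, the value of $g_1$ at $t=0$ is a unit times $z^{ql}$ for a constant $l$. Thus $\psi(g_1\widetilde M)=z^{ql}\Lambda$. By Lemma \ref{power}, $z^q$ is an operator on $M/(w,y)M$, and hence on the domain $\Lambda$. So $z^{-ql}\psi$ is a definable surjection $g_1\widetilde M\to\Lambda$. By \eqref{iso}, the kernel of the natural map $g_1\widetilde M\to M'$ is $(x_{c+1}^{a'},x_{c+2}^{b'})g_1\widetilde M$. Therefore $z^{-ql}\psi$ induces a definable surjection $M'\to\Lambda/(x_{c+2})$, which is (3).
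\end{proof}

\begin{proof}[Proof of Theorem \ref{family} for $k=\Fib_n$]
Put $q=E^{\Fib_{n-2}}$, $w=x_{n-2}$, $y=x_{n-1}$ and $u=x_n^{E^{\Fib_{n-1}}}$. Apply Proposition \ref{frobenius} with $c=n-2$, $a=pq$, $b=pE^{\Fib_{n-1}}$ and $\Theta=\{w^q,y^q,u\}$. By Lemma \ref{power}, $u^q=x_n^{E^{\Fib_n}}$ is an operator on $M/(w,y)M$. By (3) it is also an operator on $P/(x_1,\ldots,x_{n-1})$, and its image gives the required ideal.
\end{proof}

\section{Proof of the main theorem}\label{secproof}

\begin{proof}[Proof of Theorem \ref{main}]
(1) Put $N=E^k$. By Theorem \ref{family} and Lemma \ref{colon} there is an ideal $J=(f,b_1,\ldots,b_m):b_0$ of $A$ with
$$
JP=(x_1,\ldots,x_{n-1},x_n^N)P,
$$
where $m$ is constant, $f\neq0$, and $f,b_0,\ldots,b_m$ have degree $O(E)$. Every element of $J$ of degree less than $N$ vanishes on the $x_n$-axis, but some element of $J$ does not. So $J$ is not generated in degrees less than $N$.

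By Theorem \ref{glue}, there is a constant $C$ such that for every $d\geq CE$ some nondegenerate $n$-fold $X_d\subset\mathbb P^{n+e}$ of degree $d$ has $\delta(X_d)\geq E^k$. Given a large $d$, let $E$ be the largest power of $p$ with $CE\leq d$. Then
$$
\reg X_d\geq\delta(X_d)\geq\big(d/(pC)\big)^k.
$$

(2) A general linear projection $X\to\mathbb P^n$ is finite and separable of degree $d$. Let $R\subseteq S(X)$ be the corresponding Noether normalization. A general linear form $t$ generates the extension of fraction fields, and its minimal polynomial $G\in R[T]$ is homogeneous and monic of degree $d$. The derivative $G'(t)$ is nonzero, and by Euler's formula for the trace dual it multiplies the integral closure of $R[t]$ into $R[t]$. So $G'(t)S(X)$ is an ideal of $R[t]=R[T]/(G)$. Let $I\subset R[T]$ be its preimage.

Each of the $e$ remaining coordinates satisfies a monic equation of degree $d$ over $R$. Hence $S(X)$ is generated over $R$ in degrees at most $e(d-1)$, and $I$ is generated in degrees at most $(e+1)d$. Since $R[T]$ has $n+2$ variables, Proposition \ref{upper} gives $\reg I=O(d^{\Fib_{n+1}})$. The exact sequence
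$$
0\longrightarrow R[T](-d)\longrightarrow I\longrightarrow S(X)(1-d)\longrightarrow0
$$
gives the same bound for $S(X)$ as an $R[T]$-module. The local cohomology of $S(X)$ is the same over $R[T]$ as over the coordinate ring of $\mathbb P^{n+e}$, so $\reg X=\reg S(X)+1=O(d^{\Fib_{n+1}})$.
\end{proof}

\begin{Rmk}
The varieties $X_d$ all lie on one $(n+1)$-fold, the projective closure of the product of $\mathbb A^n$ with a cuspidal monomial curve. The equations of high degree are forced by a bounded infinitesimal neighborhood of the cusp locus, which has dimension $n$. The proof of the upper bound, by contrast, passes through an ideal sheaf on a space of dimension $n+1$. This accounts for the difference of one index between the two Fibonacci exponents.
\end{Rmk}

We close with the simplest instance of the construction.

\begin{Ex}
Let $n=3$ and $e=2$, and let $E$ be any positive integer. Substituting $x_1=x_2x_3^E$ shows that
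$$
(x_1-x_2x_3^E,\ x_1^E,\ x_2^{E+1}):x_2^E=(x_1,x_2,x_3^{E^2}).
$$
Theorem \ref{glue} applies with $m=2$, $D=E+1$ and $d=5E+25$. It gives the projective closure $X\subset\mathbb P^5$ of the image of the hypersurface
$$
t^d+(1+x_1)(x_1-x_2x_3^E-x_2^Et^3-x_1^Et^2-x_2^{E+1}t)=0
$$
under $(x,t)\mapsto(x,t^5,t^4)$. In every characteristic this is a nondegenerate threefold of degree $5E+25$ with $\delta(X)\geq E^2$. For $E=9$ it has degree $70$ and is not cut out as a scheme by forms of degree at most $80$.
\end{Ex}

\end{document}
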